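\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Comp}{\operatorname{Comp}}
\newcommand{\lo}{\operatorname{lo}}
\newcommand{\up}{\operatorname{up}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}

\title{A Quasi-Polynomial Time Approximation Scheme for\\ Directed Feedback Vertex Set in Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A directed feedback vertex set of a digraph is a set of vertices that meets every directed cycle. Finding one of minimum cost is NP-hard even in planar digraphs. The best published approximation ratios are $2.4$ in planar digraphs and $O(g)$ in digraphs of genus $g$. We give a quasi-polynomial time $(1+\eps)$-approximation, for arbitrary costs, in every class of digraphs that excludes a fixed minor. The same algorithm applies to feedback arc set, directed subset feedback vertex set and directed odd cycle transversal.
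\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a digraph on $n$ vertices with costs $c_v\ge 0$ for $v\in V$. The directed feedback vertex set problem (DFVS) asks for a cheapest set $X\subseteq V$ such that $G\setminus X$ has no directed cycle. It appears on Karp's list of NP-complete problems \cite{Karp}, and it models tasks such as breaking deadlocks at least cost.

In general digraphs, DFVS has an $O(\log n\log\log n)$-approximation \cite{Seymour,ENSS}. The unique games conjecture rules out every constant factor \cite{GL}, and a recent preprint \cite{OpenAI} obtains this conclusion from $\mathrm{P}\ne\mathrm{NP}$. For planar digraphs, Goemans and Williamson \cite{GW} gave a constant factor approximation, and Berman and Yaroslavtsev \cite{BY} obtained the ratio $2.4$. Sun \cite{Sun} gave an $O(g)$-approximation for digraphs of genus $g$. The arc version is polynomial-time solvable in planar digraphs by the Lucchesi--Younger theorem \cite{LY}. Planar DFVS has recently been shown to have a polynomial kernel \cite{SX} and a single-exponential parameterized algorithm \cite{LSX}.

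These results leave two questions. Can the constant factor be replaced by $1+\eps$? Is the embedding needed, or is it enough to exclude a minor? Unweighted undirected feedback vertex set does have an approximation scheme in every minor-free class \cite{FLRS}. The proof uses the fact that deleting a solution leaves a graph of bounded treewidth, and this fails for digraphs, since every graph has an acyclic orientation. We answer both questions for quasi-polynomial time algorithms. A digraph is \emph{$K_h$-minor-free} if its underlying undirected graph is.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given $\eps>0$, an integer $h$ and a $K_h$-minor-free digraph with nonnegative vertex costs, returns a $(1+\eps)$-approximation for DFVS. Its running time is $2^{\poly(h,\log n,1/\eps)}$ plus a polynomial in the input size.
\end{theorem}

We know of no published polynomial or quasi-polynomial time approximation scheme for DFVS, even for planar digraphs with unit costs. Theorem~\ref{thm:main} shows that DFVS is not APX-hard on any proper minor-closed class, unless NP has quasi-polynomial time algorithms. The running time stays quasi-polynomial when $h$, or the genus, is polylogarithmic in $n$. Unlike the algorithms of \cite{GW,BY,Sun}, ours does not run in polynomial time and does not bound an integrality gap. We leave open whether minor-free digraphs admit a polynomial-time scheme.

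We prove Theorem~\ref{thm:main} in a more general form. Let $\Gamma$ be a finite group, given by its multiplication table, and let $\lambda:E\to\Gamma$ label the arcs. A directed cycle is \emph{null} if the product of its labels, taken in order, is the identity. This does not depend on the starting vertex. The \emph{directed group feedback vertex set} problem asks for a cheapest set of vertices meeting all non-null directed cycles. See \cite{CPP} for its undirected version.

\begin{theorem}\label{thm:group}
Directed group feedback vertex set in $K_h$-minor-free digraphs has a deterministic $(1+\eps)$-approximation with running time $2^{\poly(h,\log n,\log|\Gamma|,1/\eps)}$ plus a polynomial in the input size.
\end{theorem}

Labelling every arc by $1\in\mathbb Z_{n+1}$ gives Theorem~\ref{thm:main}. Labelling the arcs that enter a given set of terminals by $1\in\mathbb Z_{n+1}$, and all others by $0$, gives directed subset feedback vertex set. Labelling every arc by $1\in\mathbb Z_2$ gives directed odd cycle transversal. For the arc versions, subdivide each arc by a vertex that carries its cost, keep the label on one of the two halves, and make the old vertices prohibitively expensive. This creates no $K_h$ minor when $h\ge4$.

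Excluding a minor is also the right hypothesis, in the following sense.

\begin{corollary}\label{cor:dich}
Let $\mathcal G$ be a class of graphs closed under topological minors, and consider DFVS on digraphs whose underlying graph is in $\mathcal G$. If $\mathcal G$ excludes some minor, there is a quasi-polynomial time approximation scheme. Otherwise, achieving any given constant ratio is as hard as in general digraphs.
\end{corollary}

\subsection{Our techniques}

We guess polylogarithmically many bits about an optimal solution $X$, use them to split the instance into two smaller ones at a small loss, and recurse. This outline is common to many quasi-polynomial schemes, see for instance \cite{AW}. The work lies in the split, which has three steps.

First we find a set $K$ that is the union of a few directed paths avoiding $X$. After $K$ and a cheap set are removed, each vertex reaches, and is reached from, only a tiny part of the instance (Section~\ref{sec:paths}). Separators made of directed paths were introduced for planar digraphs by Thorup \cite{Thorup}, and path separators of undirected minor-free graphs by Abraham and Gavoille \cite{AG}. We obtain ours by adapting the arguments of Alon, Seymour and Thomas \cite{AST} and Plotkin, Rao and Smith \cite{PRS}. We need neither embeddings nor the graph minor structure theorem. The aim of meeting an unknown solution in few vertices is familiar from pattern covering \cite{FLMPPS,MPP}.

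The main obstacle is that one cannot simply cut the instance along $K$. The two sides would have to agree on how the paths of $K$ interleave in a topological order of $G\setminus X$, and this is far too much information to guess. We can only afford to divide the order into a few intervals, called \emph{slabs}, and to guess the slab of each vertex of $K$. That takes care of the cycles which meet $K$ in two different slabs, but not of those which meet $K$ in just one.

The second step handles these cycles (Section~\ref{sec:split}). We contract the connected pieces of $K$ within each slab, called \emph{cells}, and compute a second separator, which passes through very few cells. It defines two sides with a small overlap. A flow computation then either cheaply cuts all remaining cycles that use cells on both sides, or finds a path avoiding $X$ that joins two cells of one slab. In the latter case we add the path to $K$ and try again with fewer cells.

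Finally, for each of the few slabs that have a cell on the second separator, we pay for the part of a previously known solution that lies in the slab. The order inside such a slab then no longer matters. The guesses are passed to the two smaller instances as constraints on walks, and these constraints can themselves be split along $K$ at the next level (Section~\ref{sec:alg}). Working relative to a known solution, and reducing to cuts between ordered terminals, are ideas from the parameterized algorithm of Chen et al.\ \cite{CLLOR}.

We make no attempt to minimize the degree of the polynomial in the exponent.

\section{Preliminaries}\label{sec:prelim}

Digraphs have no loops but may have parallel arcs. Paths, walks and cycles are directed, and a single vertex counts as a path. The words \emph{connected}, \emph{adjacent} and \emph{minor} refer to the underlying graph. For a real function $f$ on $V$ we write $f(S)=\sum_{v\in S}f(v)$. For a walk $R$, the product of its labels is $\lambda(R)$. Logarithms are to base $2$.

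Two vertices of a digraph $H$ are \emph{comparable} if one can be reached from the other. Let $\Comp_H(v)$ be the set of vertices comparable with $v$, including $v$. If $R$ is a path of $H$ from $a$ to $b$, then
\begin{equation}\label{eq:comp}
\Comp_H(v)\subseteq \Comp_H(a)\cup\Comp_H(b)\qquad\text{for every vertex $v$ of $R$.}
\end{equation}

The four propositions in this section are standard in nature. Their proofs are deferred to Section~\ref{sec:aux}.

\begin{prop}\label{prop:round}
It suffices to prove Theorem~\ref{thm:group} for integer costs between $1$ and $O(n^2/\eps)$.
\end{prop}

We assume such costs from now on, and we keep only one of any set of parallel arcs with equal labels. Fix an integer $N=\poly(n,|\Gamma|,1/\eps)$ larger than $n$, $|E|$, $|\Gamma|$ and $c(V)$, and put $L=\lceil\log N\rceil$. The values $N$ and $L$ stay fixed during the recursion, while $G=(V,E)$ and $n$ refer to the digraph at hand. The accuracy parameters $\eps,\delta,\gamma,\eta$ are reciprocals of positive integers. \emph{Polynomial} means polynomial in the input size, $N$, $h$ and these integers.

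Some of our procedures refer to objects, such as an optimal solution, which they do not know. A procedure \emph{guesses} $b$ bits if it reads an extra string of $b$ bits. Its guarantee is then claimed for at least one string, which may depend on the unknown objects. The final algorithm tries all strings.

We use Menger's theorem in the following form. Given $S,T\subseteq V$, possibly intersecting, one can find in polynomial time a set $F$ meeting all $S$--$T$ paths, together with a list of $c(F)$ such paths (with repetitions) that uses each vertex $v$ at most $c_v$ times.

\begin{prop}\label{prop:pot}
A strongly connected labelled digraph has only null cycles if and only if it has a \emph{potential}, that is, a map $\pi$ from its vertices to $\Gamma$ with $\pi(u)\lambda(uv)=\pi(v)$ for every arc $uv$.
\end{prop}

The next statement is a form of the multiplicative weights method \cite{AHK}.

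\begin{prop}\label{prop:mw}
Let $J$ be a finite nonempty set and $\Delta$ a positive integer. Suppose an oracle, given positive weights $y$ on $J$, returns a vector $a\in[0,\Delta]^J$ with $\sum_j y_ja_j\le\sum_j y_j$. Then $\Delta\lceil\log(2|J|)\rceil$ calls suffice to obtain a list of oracle answers whose average is at most $4$ in every coordinate.
\end{prop}

The last one follows from the halving argument for cuts between ordered terminals, see \cite{EJTT}.

\begin{prop}\label{prop:skew}
Given a digraph and vertex sets $S_1,\dots,S_m,T_1,\dots,T_m$, one can find in polynomial time a set $F$ and a list of $c(F)$ paths with the following properties. The set $F$ meets all $S_j$--$T_j$ paths, for every $j$. Each listed path runs from some $S_i$ to some $T_j$ with $i\ge j$. Every set $X$ that meets all listed paths satisfies $c(F)\le(1+\log m)\,c(X)$.
\end{prop}

\section{Limiting reachability with a few directed paths}\label{sec:paths}

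In this section we prove the following.

\begin{theorem}\label{thm:local}
Suppose we are given a $K_h$-minor-free digraph $G$, a parameter $\eta$ and a positive integer $W\le N$. Let $X\subseteq V$ with $c(X)\le W$ and $w:V\to\mathbb R_{\ge0}$ with $w(V)=2$ be unknown. By guessing $\poly(h,L,1/\eta)$ bits, we can compute in polynomial time disjoint sets $K,Z\subseteq V$ such that
\begin{enumerate}[(i)]
\item $K$ is given as a union of $\poly(h,L,1/\eta)$ paths that avoid $X$;
\item $c(Z\setminus X)\le\eta W$;
\item $w(\Comp_H(v))\le\eta$ for every vertex $v$ of $H=G\setminus(K\cup Z)$.
\end{enumerate}
\end{theorem}

We start with a separator lemma, which we use again in Section~\ref{sec:split}. It is the only place where the excluded minor plays a role.

\begin{definition}
Let $\ell:V\to\mathbb R_{\ge0}$ be vertex lengths. A \emph{link} is a path whose internal vertices have total length at most $1$. For $B\subseteq V$ and $u,v\in V\setminus B$, let $d_B(u,v)$ be the least number of links of $G\setminus B$ needed to travel from $u$ to $v$, where each link may be traversed forwards or backwards. Distances between sets are minima, and the minimum of the empty set is $\infty$.
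\end{definition}

Subpaths of links are links. The function $d_B$ is symmetric, satisfies the triangle inequality, and can be evaluated by shortest path computations. Put
\[
\rho(\gamma)=4(L+1)/\gamma,\qquad t(\gamma)=h^2\,(2\rho(\gamma)+2)=O(h^2L/\gamma).
\]

\begin{lemma}\label{lem:sep}
Let $G$ be $K_h$-minor-free, with lengths $\ell$ and positive vertex weights $\mu$ and $\nu$. In polynomial time we can partition $V$ into sets $B,P,M,Q$ such that $B$ is a union of at most $t(\gamma)$ links and
\[
d_B(P,Q)\ge3,\qquad \mu(P),\mu(Q)\le\tfrac34\mu(V),\qquad \nu(M)\le\gamma\,\nu(V).
\]
\end{lemma}

\begin{proof}
Write $\rho=\rho(\gamma)$ and $\nu'(v)=\nu(v)+\nu(V)/n$. Then $\nu'(V)=2\nu(V)$, and $\nu'(v)\ge\nu'(V)/(2n)$ for all $v$.

We maintain a partition $(B,P,M,Q)$ with $d_B(P,Q)\ge3$, starting from $Q=V$. The set $B$ is the disjoint union of \emph{branch sets}. These are connected and pairwise adjacent, and each is a union of at most $h(2\rho+2)$ links. As $G$ has no $K_h$ minor, there are always fewer than $h$ branch sets. For a branch set $B_i$, let $\partial B_i$ be the set of vertices of $V\setminus B$ adjacent to $B_i$. While $\mu(Q)>\frac34\mu(V)$, we perform the first of the following steps that applies.

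\emph{Step 1: some branch set has $d_B(\partial B_i,Q)\ge3$.} Move $B_i$ from $B$ to $P$. Suppose that afterwards one could travel from $Q$ to $P$ along at most two links. The route must meet $B_i$, since otherwise it existed before. Stopping just before its first vertex in $B_i$ shows that $d_B(Q,\partial B_i)\le2$ held before the move, a contradiction.

\emph{Step 2: all $q,q'\in Q$ have $d_B(q,q')\le2\rho$.} Choose $q\in Q$. Since Step 1 does not apply, $q$ can be joined to each set $\partial B_i$ by at most $2\rho+2$ links of $G\setminus B$. The union of $q$ and these links is connected, disjoint from $B$, and adjacent to every branch set. Remove its vertices from $P$, $M$ and $Q$, and make it a new branch set. Enlarging $B$ does not decrease $d_B$.

\emph{Step 3: some $q,q'\in Q$ have $d_B(q,q')>2\rho$.} The balls of radius $\rho$ around $q$ and $q'$ are disjoint. So we may assume that the sets $Q_r=\{v\in Q:d_B(q,v)\le r\}$ satisfy $\mu(Q_\rho)\le\frac12\mu(V)$. There is an $r\in\{0,2,\dots,\rho-2\}$ with
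\[
\nu'(Q_{r+2})\le(1+\gamma/2)\,\nu'(Q_r),
\]
because $\nu'(Q_0)\ge\nu'(V)/(2n)$ and $(1+\gamma/2)^{\rho/2}\ge2^{L+1}>2n$. Move $Q_r$ to $P$ and $Q_{r+2}\setminus Q_r$ to $M$. By the triangle inequality, $d_B(P,Q)\ge3$ still holds.

Steps 2 and 3 shrink $Q$, no step enlarges $Q$, and Step 1 occurs at most as often as Step 2. So we stop after at most $2n$ steps, with $\mu(Q)\le\frac34\mu(V)$. The last step changes $Q$, so it is Step 2 or Step 3. Before it we had $\mu(P)<\frac14\mu(V)$, and it adds at most $\frac12\mu(V)$ to $\mu(P)$. Finally, the sets $Q_r$ from different executions of Step 3 are disjoint, so $\nu(M)\le\frac\gamma2\nu'(V)=\gamma\nu(V)$.
\end{proof}

By varying the lengths, we can make $B$ nearly avoid an unknown set.

\begin{lemma}\label{lem:list}
Let $G$ be $K_h$-minor-free, let $0<\beta\le N$ and $\gamma\le1/128$, and write $t=t(\gamma)$. In polynomial time we can compute a list of tuples $(B,Z,U_1,U_2)$ of vertex sets such that the following hold.
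\begin{enumerate}[(i)]
\item In every tuple, $B$ is a union of at most $t$ paths and $c(Z)\le4\beta$. For every vertex $v$ of $H=G\setminus(B\cup Z)$, the set $\Comp_H(v)$ is contained in $U_1$ or in $U_2$.
\item For every $X\subseteq V$ and $w:V\to\mathbb R_{\ge0}$, some tuple satisfies
\[
|B\cap X|\le t\,(2+16c(X)/\beta),\qquad w(U_1\cap U_2)\le16\gamma\,w(V),\qquad |U_1|,|U_2|\le\tfrac78n.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We describe an oracle for Proposition~\ref{prop:mw} with $J=V\times\{1,2\}$ and $\Delta=N/\gamma$. Given $y$, let $\sigma=\sum_v y_{v,1}$, and apply Lemma~\ref{lem:sep} with
\[
\ell(v)=\frac{\beta\,y_{v,1}}{\sigma c_v},\qquad \mu(v)=1,\qquad \nu(v)=y_{v,2}.
\]
Note that $\sum_vc_v\ell(v)=\beta$. Put $U_1=P\cup M$ and $U_2=Q\cup M$.

Let $P^+=\{v:d_B(v,P)\le1\}$, and define $Q^+$ in the same way. These two sets are disjoint. A path of $G\setminus B$ from $P$ to a vertex outside $P^+$ is not a link, so it has length more than $1$. By Menger's theorem, all such paths can be met by a set of cost at most $\sum_vc_v\ell(v)=\beta$. The same holds for paths in the opposite direction, and with $Q$ in place of $P$. Let $Z$ be the union of these four sets. In $H$, a vertex comparable with a vertex of $P$ lies in $P^+$, and a vertex comparable with a vertex of $Q$ lies in $Q^+$. Hence each set $\Comp_H(v)$ misses $P$ or misses $Q$. This proves (i).

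Let $B^\circ$ be the set of internal vertices of the links that form $B$. Then $\ell(B^\circ)\le t$ and $|B\setminus B^\circ|\le2t$. The oracle returns the vector with $a_{v,1}=\beta/(tc_v)$ for $v\in B^\circ$, with $a_{v,2}=1/\gamma$ for $v\in M$, and with all other entries $0$. This is a valid answer, since
\[
\sum_vy_{v,1}a_{v,1}=\sigma\,\ell(B^\circ)/t\le\sigma\qquad\text{and}\qquad\sum_vy_{v,2}a_{v,2}=\nu(M)/\gamma\le\nu(V).
\]
Our list consists of the tuples produced by the calls in Proposition~\ref{prop:mw}. For a uniformly random tuple and every vertex $v$, we have $\Pr[v\in B^\circ]\le4tc_v/\beta$ and $\Pr[v\in M]\le4\gamma$. By Markov's inequality, each of the bounds
\[
|B^\circ\cap X|\le16t\,c(X)/\beta,\qquad w(M)\le16\gamma\,w(V),\qquad |M|\le16\gamma n
\]
fails with probability at most $1/4$. So some tuple satisfies all three. As $16\gamma\le1/8$, this gives (ii).
\end{proof}

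\begin{proof}[Proof of Theorem~\ref{thm:local}]
Put $d=6L$, $\gamma=1/(128d)$, $r=4d/\eta$ and $\beta=\eta W/(4r)$. We build a binary tree of vertex sets with root $V$. At a node $U$ we guess whether $w(U)\le\eta$. If so, $U$ is a leaf. If not, we apply Lemma~\ref{lem:list} to $G[U]$, guess a tuple $(B_U,Z_U,U_1,U_2)$ that satisfies part (ii) of that lemma for $X\cap U$ and $w$, and guess the set $B_U\cap X$. The children of $U$ are $U_1$ and $U_2$.

Since $(7/8)^dn<1$, the tree has depth at most $d$. The weights of the nodes at any one depth sum to at most $2(1+16\gamma)^d\le4$. So there are at most $r$ internal nodes. Each has $|B_U\cap X|\le t(\gamma)(2+64r/\eta)$. Hence we guess $\poly(h,L,1/\eta)$ bits in all. Taking unions over the internal nodes, let
\[
K=\bigcup_U(B_U\setminus X),\qquad Z=\Bigl(\bigcup_U(B_U\cup Z_U)\Bigr)\setminus K.
\]
Deleting $X$ breaks each path of $B_U$ into at most $|B_U\cap X|+1$ paths, which gives (i). The set $Z\setminus X$ lies in $\bigcup_UZ_U$, so it costs at most $4\beta r=\eta W$, which gives (ii).

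For (iii), suppose that $\Comp_H(v)$ is contained in an internal node $U$. Every path of $H$ that starts or ends at $v$ lies in $\Comp_H(v)$, so it is a path of $G[U]\setminus(B_U\cup Z_U)$. By Lemma~\ref{lem:list}(i), $\Comp_H(v)$ is contained in a child of $U$. Descending from the root, we find a leaf that contains $\Comp_H(v)$.
\end{proof}

\section{Splitting the digraph into two sides}\label{sec:split}

In this section $G$ is $K_h$-minor-free, $A\subseteq V$ is a known set, and $X\subseteq V$ is an unknown set with $W:=c(X\cup A)>0$. Given $\delta$, put
\[
\gamma=\frac{\delta}{100L},\qquad t=t(\gamma),\qquad \eta=\frac\gamma t .
\]

List the strong components of $G\setminus X$ in topological order. As long as two consecutive sets in the list have a union $S$ with $c(A\cap S)\le\eta W$, replace them by $S$. Call the resulting sets $V_1,\dots,V_m$ the \emph{slabs}, and call $V_j$ \emph{light} if $c(A\cap V_j)\le\eta W$. The slabs have three properties.
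\begin{itemize}
\item The slab index never decreases along a walk of $G\setminus X$.
\item A slab that is not light is a single strong component of $G\setminus X$.
\item We have $m\le2/\eta+1$, since $c(A\cap(V_j\cup V_{j+1}))>\eta W$ for all $j<m$.
\end{itemize}

\begin{theorem}\label{thm:split}
By guessing $\poly(h,L,1/\delta)$ bits, we can compute in polynomial time vertex sets $K,Z,U_1,U_2$ with $K\cap Z=\emptyset$, the slab index of every vertex of $K$, and the indices of at most $2t$ \emph{marked} slabs, such that
\begin{enumerate}[(a)]
\item $K$ is given as a union of $\poly(h,L,1/\delta)$ paths that avoid $X$;
\item $|U_1|,|U_2|\le\frac78n$, \ $c((X\cup A)\cap U_1\cap U_2)\le10\gamma W$, \ and \ $c(Z\setminus X)\le21\gamma LW$;
\item every walk of $G\setminus(K\cup Z)$ lies in $U_1$ or in $U_2$;
\item if a cycle of $G\setminus Z$ meets $K$, and all its vertices in $K$ belong to the same unmarked slab, then it lies in $U_1$ or in $U_2$.
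\end{enumerate}
\end{theorem}

\begin{proof}
Guess $W$ and $m$. Let $w(v)=1/n+c_v/W$ for $v\in X\cup A$, and $w(v)=1/n$ otherwise. Then $w(V)=2$. Apply Theorem~\ref{thm:local}, and call the resulting sets $K$ and $Z_0$. The slab index is monotone along each path of $K$, so we can guess it everywhere on $K$ with $O(mL)$ bits per path.

A \emph{cell} of slab $j$ is a connected component of $G[K\cap V_j]$. Each path of $K$ meets each slab in at most one subpath. So there are $\poly(h,L,1/\delta)$ cells at the start.

We now proceed in rounds. Each round either finishes the construction, or adds to $K$ one path that avoids $X\cup Z_0$ and reduces the number of cells. In each round, $H$ denotes the current digraph $G\setminus(K\cup Z_0)$. As $K$ only grows, we always have $w(\Comp_H(v))\le\eta$ for all vertices $v$ of $H$.

\medskip
\emph{The second separator.} Obtain $G'$ from $G\setminus Z_0$ by contracting each cell to a vertex and dropping loops. Then $G'$ is $K_h$-minor-free, and its vertices are the cells and the vertices of $H$. (If $G'$ is empty, take $Z=V$ and $U_1=U_2=\emptyset$.) Give the cells length $2$ and all other vertices length $0$. The links of $G'$ are then the paths that have no cell as an internal vertex. Let $\mu$ count the vertices of $G$ represented by a vertex of $G'$, and extend $w$ to cells by summation.

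We use Lemma~\ref{lem:sep} on $G'$ as an oracle for Proposition~\ref{prop:mw}, with $J=V(G')$ and $\Delta=1/\gamma$. The oracle sets $\nu=y$, and returns the vector that is $1/\gamma$ on $M$ and $0$ elsewhere. We obtain a list of partitions in which each vertex belongs to $M$ at most a $4\gamma$ fraction of the time. Guess a partition $(B,P,M,Q)$ in the list with
\[
w(M)\le4\gamma\,w(V)=8\gamma .
\]

The set $B$ is a union of at most $t$ links. So it contains at most $2t$ cells, and we mark their slabs. (Marks from earlier rounds are discarded.) Moreover, $B\cap V(H)$ is a union of at most $t$ paths of $H$. Let $B^+$ be the union of the sets $\Comp_H(v)$ over $v\in B\cap V(H)$. By \eqref{eq:comp},
\[
w(B^+)\le2t\eta=2\gamma .
\]

Call a cell $D\notin B$ \emph{left} if $d_B(D,Q)\ge2$, and \emph{right} otherwise. Since $d_B(P,Q)\ge3$, every right cell has $d_B(D,P)\ge2$. Define the following subsets of $V$:
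\begin{align*}
U_0&=B^+\cup(M\cap V(H)),\\
U_1&=U_0\cup(P\cap V(H))\cup\{v:\ v\text{ lies in a left cell}\},\\
U_2&=U_0\cup(Q\cap V(H))\cup\{v:\ v\text{ lies in a right cell}\}.
\end{align*}
Then $U_1\cap U_2=U_0$ and $w(U_0)\le10\gamma$, so
\begin{equation}\label{eq:overlap}
c((X\cup A)\cap U_0)\le10\gamma W.
\end{equation}
Every left cell belongs to $P\cup M$. As $w\ge1/n$ on $V$, we get
\[
|U_1|\le\mu(P)+\mu(M)+|B^+|\le(\tfrac34+10\gamma)n\le\tfrac78n.
\]
The same bound holds for $U_2$.

\begin{claim}\label{cl:walks}
Every walk $R$ of $H$ lies in $U_1$ or in $U_2$. Suppose in addition that $R$ starts at an out-neighbour of a cell $D\notin B$, or ends at an in-neighbour of such a cell. Then $R$ lies in $U_1$ if $D$ is left, and in $U_2$ if $D$ is right.
\end{claim}

\begin{proof}
If $R$ meets $B$, then it lies in $B^+\subseteq U_1\cap U_2$. Suppose that $R$ avoids $B$. Any two of its vertices are then joined by a link of $G'\setminus B$, so $R$ cannot meet both $P$ and $Q$. Under the additional assumption, every vertex of $R$ is also joined to $D$ by a link of $G'\setminus B$. So $R$ misses $Q$ if $D$ is left, and misses $P$ if $D$ is right.
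\end{proof}

\emph{Merging or cutting.} Let $S_j$ be the set of vertices of $U_0$ that are out-neighbours of a left cell of slab $j$. Let $T_j$ be the set of vertices of $U_0$ that are in-neighbours of a right cell of slab $j$. Apply Proposition~\ref{prop:skew} to $G[U_0]$ and these sets, obtaining a set $F$ and a list of paths. Guess which of the following cases holds.

\emph{Case 1: some listed path avoids $X$.} Guess this path. It runs from $S_i$ to $T_j$ with $i\ge j$. Adding an arc at each end gives a path $R$ of $G\setminus(X\cup Z_0)$ from a left cell of slab $i$ to a right cell of slab $j$. The slab index does not decrease along $R$. Therefore $i=j$ and all of $R$ lies in $V_j$. Add $R$ to $K$. We know the slab of each new vertex. At least two cells of slab $j$ merge, and no new cell is created. Start the next round.

\emph{Case 2: every listed path meets $X$.} By Proposition~\ref{prop:skew}, \eqref{eq:overlap} and $m\le n$,
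\[
c(F)\le(1+\log m)\,c(X\cap U_0)\le20\gamma LW.
\]
We stop and output $Z=Z_0\cup F$, together with $K$, $U_1$, $U_2$ and the marked slabs.

\medskip
The number of rounds is at most one more than the initial number of cells. Each round guesses only one bit and at most two positions in lists of polynomial length. This proves (a) and the bound on the number of guessed bits. We have $c(Z\setminus X)\le\eta W+c(F)\le21\gamma LW$, which completes (b). Part (c) follows from Claim~\ref{cl:walks}.

For (d), let $C$ be a cycle of $G\setminus Z$ that meets $K$, and does so only in the unmarked slab $j$. Every cell that $C$ meets is left or right. If all of them are left, then Claim~\ref{cl:walks}, applied to the maximal subpaths of $C$ in $H$, shows that $C$ lies in $U_1$. If all of them are right, then $C$ lies in $U_2$. Otherwise, $C$ has a subpath from a left cell to a right cell with all its internal vertices in $H$. It has at least one internal vertex, because distinct cells of one slab are not adjacent. By Claim~\ref{cl:walks}, its interior lies in both $U_1$ and $U_2$. The interior is therefore an $S_j$--$T_j$ path of $G[U_0]$. So it meets $F\subseteq Z$, a contradiction.
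\end{proof}

\section{Solving the two sides recursively}\label{sec:alg}

Theorem~\ref{thm:split} does not account for cycles that meet $K$ in two slabs or in a marked slab. We deal with these by adding constraints to the smaller instances.

For a group $\Gamma$, let $\widehat\Gamma=\Gamma\cup\{\bot,\top\}$. We order this set by $\bot<g<\top$ for all $g\in\Gamma$, with no relation between distinct group elements. It is a lattice, with join $\vee$ and meet $\wedge$. We put $\bot g=\bot$ and $\top g=\top$. Right multiplication by a group element is then an automorphism of the lattice.

\begin{definition}
A \emph{test} $\tau$ on $G$ consists of a group $\Gamma_\tau$ of order at most $N$, a labelling $\lambda_\tau:E\to\Gamma_\tau$, and bounds $\lo,\up:V\to\widehat\Gamma_\tau$. A set $X$ \emph{passes} $\tau$ if every walk $R$ of $G\setminus X$, from a vertex $u$ to a vertex $v$, satisfies
\[
\lo(u)\,\lambda_\tau(R)\le\up(v).
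\]
A \emph{witness} for $X$ is a map $\phi:V\setminus X\to\widehat\Gamma_\tau$ such that $\lo\le\phi\le\up$ on $V\setminus X$, and $\phi(u)\lambda_\tau(uv)\le\phi(v)$ for every arc $uv$ of $G\setminus X$.
\end{definition}

A set passes a test if and only if it has a witness. Indeed, given a witness, we can chain its inequalities along any walk. Conversely, if $X$ passes, let $\phi(v)$ be the join of $\lo(u)\lambda_\tau(R)$ over all walks $R$ of $G\setminus X$ that end at $v$, where $u$ is the first vertex of $R$. This map can be computed by propagating values along arcs, since each value rises at most twice. So tests can be checked in polynomial time.

Along a path of $G\setminus X$, a witness takes first the value $\bot$, then group elements, then the value $\top$, and any of the three stretches may be empty. In the middle stretch each value determines the next. Thus \emph{the values of a witness along a path are described by $O(L)$ bits}.

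An \emph{instance} $I$ consists of a $K_h$-minor-free digraph $G$ with costs $c$ and labels $\lambda$, a set $A\subseteq V$ that meets all non-null cycles, and a collection of tests. A \emph{solution} is a vertex set that meets all non-null cycles and passes all the tests. The word \emph{null} always refers to $\lambda$. The set $A$ need not pass the tests, and $V$ is always a solution. By Proposition~\ref{prop:pot} and the remarks above, solutions can be recognized in polynomial time.

\begin{lemma}\label{lem:rec}
Let $I$ be an instance with $k$ tests, and let $X$ be an unknown solution with $W=c(X\cup A)>0$. By guessing $(k+1)\poly(h,L,1/\delta)$ bits, we can compute in polynomial time a set $Z^*$ and instances $I_1,I_2$ with the following properties.
\begin{enumerate}[(i)]
\item The instance $I_i$ is on an induced subgraph $G_i$ with at most $\frac78n$ vertices. It has the inherited costs and labels, the set $A_i=A\cap V(G_i)$, and at most $k+\poly(h,L,1/\delta)$ tests.
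\item There are solutions $X_i$ of $I_i$ with
\[
c(Z^*)+c(X_1)+c(X_2)\le c(X)+\delta W,\qquad c(X_1\cup A_1)+c(X_2\cup A_2)\le(1+\delta)W.
\]
\item If $Y_1$ and $Y_2$ are any solutions of $I_1$ and $I_2$, then $Z^*\cup Y_1\cup Y_2$ is a solution of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:split}, keep its notation, and guess which marked slabs are light. Let $X'$ be the union of $X$ and the sets $A\cap V_j$ over all marked light slabs $V_j$. Then
\begin{equation}\label{eq:xprime}
X\subseteq X'\subseteq X\cup A,\qquad c(X')\le c(X)+2t\eta W=c(X)+2\gamma W.
\end{equation}
We know the set $K\cap X'$, because $K$ avoids $X$ and we know the slabs of its vertices. Put
\[
K^*=K\setminus X',\qquad Z^*=Z\cup(K\cap X'),\qquad G_i=G[U_i\setminus Z^*].
\]

\emph{New tests.} For each test of $I$, fix a witness for $X$. We also introduce the following tests on $G$, each with bounds $\lo\equiv\bot$ and $\up\equiv\top$, and each with a specified witness $\phi$.
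\begin{enumerate}[(T1)]
\item For each $j<m$, take the trivial group. Let $\phi=\bot$ on $V_1\cup\dots\cup V_j$ and $\phi=\top$ on the later slabs. This is a witness for $X$.
\item For each marked slab $V_j$ that is not light, take the group $\Gamma$ and the labels $\lambda$. The slab is a strong component of $G\setminus X$, so it has a potential by Proposition~\ref{prop:pot}. Let $\phi$ be this potential on $V_j$, with $\phi=\bot$ on earlier slabs and $\phi=\top$ on later slabs. This is a witness for $X$.
\item For each marked light slab $V_j$, take the group $\mathbb Z_{n+1}$. Label an arc by $1$ if its head is in $A$, and by $0$ otherwise. Let $\phi=0$ on $V_j$, with $\phi=\bot$ on earlier slabs and $\phi=\top$ on later slabs. Restricted to $V\setminus X'$, this is a witness for $X'$, because $V_j\setminus X'$ is disjoint from $A$.
\end{enumerate}
There are at most $2m$ new tests. A witness for $X$ restricts to a witness for $X'$. So every test $\tau$, old or new, now comes with a witness $\phi_\tau$ for $X'$. For (T1) and (T3) we already know its values on $K^*$. For the old tests and (T2) we guess the witness for $X$ along the paths of $K$, using $O(L)$ bits per test and path.

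\medskip
\emph{Fixing the witnesses on $K^*$.} Replace each test $\tau$ by the test $\tau^*$ that has the same group and labels, and the following bounds. For $v\in K^*$, let $\lo^*(v)=\up^*(v)=\phi_\tau(v)$. For $v\notin K^*$, let
\[
\lo^*(v)=\lo(v)\vee\bigvee_{uv\in E,\ u\in K^*}\phi_\tau(u)\lambda_\tau(uv),\qquad
\up^*(v)=\up(v)\wedge\bigwedge_{vu\in E,\ u\in K^*}\phi_\tau(u)\lambda_\tau(vu)^{-1}.
\]
We have $\lo\le\lo^*$ and $\up^*\le\up$. The map $\phi_\tau$ is still a witness for $X'$ with respect to $\tau^*$, since the new bounds follow from its inequalities on arcs. The tests of $I_i$ are the restrictions of all the tests $\tau^*$ to $G_i$. The set $A_i$ meets all non-null cycles of $G_i$, so $I_i$ is an instance and (i) holds.

\medskip
\emph{Proof of (ii).} Let $X_i=X'\cap V(G_i)$. Then $G_i\setminus X_i$ is a subgraph of $G\setminus X'$, so $X_i$ is a solution of $I_i$. The set $Z^*$ is disjoint from both $G_i$, and $Z^*\setminus X'\subseteq Z\setminus X$. By \eqref{eq:xprime} and Theorem~\ref{thm:split}(b),
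\begin{align*}
c(Z^*)+c(X_1)+c(X_2)&\le c(Z\setminus X)+c(X')+c(X'\cap U_1\cap U_2)\\
&\le c(X)+(21L+12)\gamma W\ \le\ c(X)+\delta W.
\end{align*}
Also $X_i\cup A_i\subseteq(X\cup A)\cap U_i$, so $c(X_1\cup A_1)+c(X_2\cup A_2)\le W+10\gamma W$.

\medskip
\emph{Proof of (iii).} Let $Y=Z^*\cup Y_1\cup Y_2$.

\begin{claim}\label{cl:glue}
The set $Y$ passes every test $\tau^*$ on $G$.
\end{claim}

\begin{proof}
Cut a walk of $G\setminus Y$ into pieces, each of which is a single vertex of $K^*$ or a maximal subwalk in $G\setminus(K\cup Z)$. Every piece $R$, from $u$ to $v$ say, satisfies $\lo^*(u)\lambda_\tau(R)\le\up^*(v)$. This is clear for a vertex of $K^*$. A piece of the other kind lies in some $U_i$ by Theorem~\ref{thm:split}(c), so it is a walk of $G_i\setminus Y_i$, and $Y_i$ passes the restriction of $\tau^*$.

An arc $uv$ between consecutive pieces has at least one end in $K^*$, and it satisfies $\up^*(u)\lambda_\tau(uv)\le\lo^*(v)$. If exactly one end is in $K^*$, this follows from the definition of the bounds. If both are, it holds because $\phi_\tau$ is a witness. Chaining these inequalities along the walk proves the claim.
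\end{proof}

In particular, $Y$ passes the tests of $I$. Moreover, for every test $\tau$, old or new,
\begin{equation}\label{eq:KK}
\phi_\tau(u)\,\lambda_\tau(R)\le\phi_\tau(v)\qquad\text{for every walk $R$ of $G\setminus Y$ from $u\in K^*$ to $v\in K^*$.}
\end{equation}

It remains to show that every cycle $C$ of $G\setminus Y$ is null. If $C$ lies in some $U_i$, then it is a cycle of $G_i\setminus Y_i$, and we are done. Assume that it does not. By Theorem~\ref{thm:split}(c), $C$ meets $K$, and all its vertices in $K$ belong to $K^*$. By \eqref{eq:KK} for the tests (T1), no walk of $G\setminus Y$ leads from a vertex of $K^*$ to a vertex of $K^*$ in an earlier slab. So all vertices of $C$ in $K$ belong to one slab $V_j$. By Theorem~\ref{thm:split}(d), this slab is marked.

Let $\tau$ be the test (T2) or (T3) for $V_j$, and view $C$ as a closed walk at a vertex $u\in K^*\cap V_j$. Then $\phi_\tau(u)$ is a group element, and \eqref{eq:KK} gives $\phi_\tau(u)\lambda_\tau(C)\le\phi_\tau(u)$. So $\lambda_\tau(C)$ is the identity. For (T2), this says that $C$ is null. For (T3), it says that the number of vertices of $A$ on $C$ is divisible by $n+1$. Then $C$ avoids $A$, so again $C$ is null.
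\end{proof}

\begin{algorithm}[t]
\caption{$\textsc{Solve}(I)$}\label{alg}
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{An instance $I$ on a digraph $G=(V,E)$.}
\Output{A solution of $I$.}
\lIf{$\emptyset$ is a solution of $I$}{\Return $\emptyset$}
$Y^{\mathrm{best}}\leftarrow V$\;
\ForEach{string of guessed bits for Lemma~\ref{lem:rec}}{
  run the procedure of Lemma~\ref{lem:rec} on this string, within its time bound\;
  \If{it outputs $Z^*,I_1,I_2$ as in Lemma~\ref{lem:rec}(i)}{
    $Y\leftarrow Z^*\cup\textsc{Solve}(I_1)\cup\textsc{Solve}(I_2)$\;
    \lIf{$Y$ is a solution of $I$ and $c(Y)<c(Y^{\mathrm{best}})$}{$Y^{\mathrm{best}}\leftarrow Y$}
  }
}
\Return $Y^{\mathrm{best}}$\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
Assume $\eps\le1/2$, and put $\delta=\eps/(12L)$. Algorithm~\ref{alg} always returns a solution. We show by induction on $d$ that if $I$ has fewer than $(8/7)^d$ vertices, then every solution $X$ of $I$ satisfies
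\begin{equation}\label{eq:ind}
c(\textsc{Solve}(I))\le c(X)+\bigl((1+\delta)^d-1\bigr)\,c(X\cup A).
\end{equation}
This is clear if $\emptyset$ is a solution, which includes the case $d=0$. Otherwise $W=c(X\cup A)>0$. Consider the string for which Lemma~\ref{lem:rec} holds. The set $Y$ computed for this string is a solution by part (iii). By induction and part (ii),
\[
c(Y)\le c(X)+\delta W+\bigl((1+\delta)^{d-1}-1\bigr)(1+\delta)W=c(X)+\bigl((1+\delta)^d-1\bigr)W.
\]
This proves \eqref{eq:ind}.

Now take the input digraph, with no tests and with any set $A$ that meets all non-null cycles. Let $\OPT$ be the optimal cost. We may assume $\OPT\ge1$. We can use $d=6L$ in \eqref{eq:ind}, and $(1+\delta)^{6L}-1\le e^{\eps/2}-1\le\eps$. So the algorithm returns a solution of cost at most $(1+\eps)\OPT+\eps\,c(A)$. Start with $A=V$ and run the algorithm $L+1$ times, each time using the previous output as $A$. The last output has cost at most
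\[
\frac{1+\eps}{1-\eps}\,\OPT+\eps^{L+1}N\le(1+4\eps)\OPT+\eps\le(1+5\eps)\OPT.
\]
Rescaling $\eps$ gives the claimed ratio.

The recursion has depth at most $6L$, and each level adds $\poly(h,L,1/\eps)$ tests. So every call has $\poly(h,L,1/\eps)$ tests and makes $2^{\poly(h,L,1/\eps)}$ recursive calls. The total time is $2^{\poly(h,L,1/\eps)}$, where $L=O(\log(n|\Gamma|/\eps))$.
\end{proof}

The same proof works if we start with $k$ tests, and the exponent then grows by a factor of $k+1$. The requirement that no path lead from $u$ to $v$ is a test: set $\lo(u)=\top$ and $\up(v)=\bot$, and leave all other bounds trivial. So directed multicut with polylogarithmically many terminal pairs also has a quasi-polynomial time approximation scheme in minor-free digraphs.

\section{Proofs of the auxiliary results}\label{sec:aux}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
If the vertices of cost $0$ meet all non-null cycles, return them. Otherwise, try all candidates for the largest cost $c_0>0$ of a vertex in an optimal solution $X$. For the right candidate, $c_0\le\OPT\le nc_0$. Put $\theta=\eps c_0/n$ and $c'_v=1+\lfloor\min\{c_v,5nc_0\}/\theta\rfloor$. Then $\theta c'(X)\le(1+\eps)\OPT$. If $Y$ is a $(1+\eps)$-approximation for $c'$, then
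\[
\sum_{v\in Y}\min\{c_v,5nc_0\}\le\theta c'(Y)\le(1+\eps)^2\,\OPT\le4nc_0 .
\]
So every vertex of $Y$ costs less than $5nc_0$, and $c(Y)\le(1+\eps)^2\OPT$. Return the cheapest solution found over all candidates, and rescale $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pot}]
If $\pi$ is a potential, then every cycle $C$ starting at $v$ has $\pi(v)\lambda(C)=\pi(v)$, so it is null. Conversely, suppose that all cycles are null. A closed walk with at least one arc contains a cycle as a consecutive subwalk, and removing this subwalk does not change the product of the labels. By induction, every closed walk has the identity as its product. Fix a vertex $r$, and for each $v$ fix a walk $R_v$ from $v$ to $r$. Every walk from $r$ to $v$ has product $\lambda(R_v)^{-1}$. Hence $\pi(v)=\lambda(R_v)^{-1}$ is a potential.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mw}]
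Let $T=\Delta\lceil\log(2|J|)\rceil$. Start with $y_j=1$ for all $j$. After receiving an answer $a$, multiply each $y_j$ by $1+a_j/\Delta$. The sum of the weights grows by a factor of at most $1+1/\Delta$ per call. Let $\sigma_j$ be the sum of the $j$th coordinates of the $T$ answers. Since $1+x\ge e^{x/2}$ on $[0,1]$, the final weight $y_j$ satisfies
\[
e^{\sigma_j/(2\Delta)}\le y_j\le|J|\,e^{T/\Delta}.
\]
Thus $\sigma_j\le2\Delta\ln|J|+2T\le4T$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:skew}]
Call the digraph $H$, and let $p=\lceil m/2\rceil$. Apply Menger's theorem to $S=\bigcup_{i\ge p}S_i$ and $T=\bigcup_{j\le p}T_j$. This gives a set $F_0$ and $c(F_0)$ paths, which we add to the list. If $X$ meets all of these paths, then $c(F_0)\le c(X)$, because each vertex $v$ lies on at most $c_v$ of them.

Let $H^+$ be induced by the vertices reachable from $S\setminus F_0$ in $H\setminus F_0$, and let $H^-$ be induced by the other vertices of $H\setminus F_0$. There is no $S_p$--$T_p$ path in $H\setminus F_0$. An $S_j$--$T_j$ path of $H\setminus F_0$ lies in $H^+$ if $j>p$, since it starts in $S$. It lies in $H^-$ if $j<p$, since it ends in $T$. Recurse on $H^+$ with the indices above $p$, and on $H^-$ with the indices below $p$, skipping a call that has no indices. Let $F$ be the union of $F_0$ and the sets returned. These sets are disjoint, so the list has $c(F)$ paths.

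Each recursive call has at most $m/2$ indices, and $H^+$ and $H^-$ are disjoint. By induction, a set $X$ that meets all listed paths satisfies $c(F)\le c(X)+(\log m)\,c(X)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dich}]
The first statement is Theorem~\ref{thm:main}. Suppose that $\mathcal G$ excludes no minor. A minor of maximum degree at most $3$ is also a topological minor, so $\mathcal G$ contains all graphs of maximum degree at most $3$.

Given an arbitrary digraph, first delete the vertices that lie on no cycle. Then replace each vertex $v$ by a path that has one vertex of cost $c_v$ for each arc incident with $v$. Attach the incoming arcs to the first vertices of this path and the outgoing arcs to the remaining ones, one arc to each. The new digraph has maximum degree at most $3$, and all its cycles through the path of $v$ contain the last vertex with an incoming arc attached. Hence feedback vertex sets can be transferred in both directions without increasing the cost.
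\end{proof}

\end{document}
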